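\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\parskip \smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\title{The avalanche exponents of the directed\\ Stochastic Sandpile Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the avalanche exponents of the stochastic sandpile model on $\Z^d$, $d\geq 2$, when the particles may jump sideways or one level down, but not up. The stationary state has an infinite-volume limit, in which an added particle causes at least $s$ jumps with probability of order $s^{-3/7}$ if $d=2$, $s^{-1/2}(\log s)^{1/4}$ if $d=3$, and $s^{-1/2}$ if $d\geq 4$. The same holds for activated random walks at every sleep rate. This proves the predictions of Kloster, Maslov and Tang and of Paczuski and Bassler (2000), extends them to correlated stationary states, and shows that the two models have the same exponents in this setting.
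\end{abstract}

\section{Introduction}

A slowly driven system displays \textit{self-organized criticality} if it settles, without any tuning, in a state where a tiny perturbation triggers events of all sizes, with power-law probabilities. Bak, Tang and Wiesenfeld \cite{BTW} introduced this notion together with a deterministic sandpile. The exponents of the power laws are expected to be universal, that is, insensitive to the details of the rules.

The two standard candidates for such universal behaviour are the \textit{stochastic sandpile model} (SSM), which goes back to Manna \cite{Ma}, and the \textit{activated random walk model} (ARW); see \cite{LS}. Rigorous work on them has mostly concerned the phase transition of the conservative system. For the SSM on $\Z^d$, the critical density is positive \cite{RS,ST} and smaller than one, as proved in \cite{HHRR} for $d=1$ and by Campailla, Forien and Taggi \cite{CFT} in every dimension. For ARW on $\Z$, it is also the density that the driven system selects \cite{HJJ}.

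Much less is known about the avalanches, which are the reason for studying these models. For the deterministic sandpile, spanning trees give access to the exponents in dimension $d\geq5$ \cite{Hut}, and avalanches in the plane were recently shown to be finite \cite{BR}. The stochastic models have no such representation. For ARW on $\Z$, there are lower bounds on the avalanche tail \cite{HJJM,JJM}, and a scaling limit of the critical flow when all jumps go in the same direction \cite{CR}. We know of no published proof of an avalanche exponent for either model in a dimension $d\geq2$.

Exact values are predicted when the sand has a preferred direction. In the directed deterministic sandpile of Dhar and Ramaswamy \cite{DR}, each site topples at most once, and in the plane the size has tail $s^{-1/3}$. Simulations \cite{PV} indicated that random topplings change the universality class. Kloster, Maslov and Tang \cite{KMT} and Paczuski and Bassler \cite{PB} then derived the tail $s^{-3/7}$ and the upper critical dimension three. Their derivations assume scaling, and they are limited to models whose stationary state is a product measure.

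In this paper we prove these predictions, up to multiplicative constants, and we find the logarithmic corrections in dimension three. We also allow sideways jumps, for which the stationary state is in general correlated and has no known closed form. The exponents turn out not to depend on the jump law, the toppling threshold or the sleep rate, nor on whether the model is the SSM or ARW. The main tool is a pair of matching estimates, which say that the fluctuations of an avalanche are governed by the number of sites that it occupies, whatever the number of particles on these sites.

\subsection{Definition and main results}

Let $d\geq2$. We think of the last coordinate as a depth and call $H_t=\{x\in\Z^d: x_d=t\}$ the \textit{level} $t$. A probability $p$ on $\Z^d$ is a \textit{directed jump law} if its support is finite, is contained in $H_0\cup H_1$, and spans $\mathbb R^d$. We write $\eps=p(H_1)>0$. For example, $p$ may be uniform on the $2d-1$ unit vectors other than $-e_d$, or it may give an arbitrarily small mass to $e_d$. After a change of coordinates, the planar model of \cite{KMT,PB} corresponds to $p(0,1)=p(1,1)=1/2$.

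In the SSM with threshold $k\geq2$, a site holding at least $k$ particles is unstable. It topples by making $k$ of them jump independently according to $p$. In ARW with sleep rate $\lambda\in(0,\infty)$, active particles jump at rate one according to $p$. An active particle which is alone falls asleep at rate $\lambda$, and it wakes up when another particle arrives. For ARW we set $k=2$. In both models a stable configuration, or \textit{state}, is then a function with values in $\{0,\dots,k-1\}$.

On a finite set $V\subset\Z^d$, the driven-dissipative chain adds an active particle at a uniform site and stabilises, killing the particles that leave $V$. It has a unique stationary distribution $\pi_V$ (Lemma \ref{lem:finite}). All our statements hold for both models and for every directed jump law. Our first theorem constructs the critical state.

\begin{theorem}\label{thm:state}
Along any increasing sequence of finite sets with union $\Z^d$, the measures $\pi_V$ converge weakly to the same translation-invariant measure $\pi$. Under $\pi$ the levels are independent, and if two events $E,E'$ depend on finite sets $F,F'$ at distance $r$, then
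\[
|\pi(E\cap E')-\pi(E)\pi(E')|\leq C(|F|+|F'|)\,e^{-cr}.
\]
\end{theorem}

A single level evolves as a $(d-1)$-dimensional model in which each jump is lost with probability $\eps$. Theorem \ref{thm:state} therefore includes the infinite-volume limit of the isotropic SSM and ARW with bulk dissipation. For the deterministic analogue, see \cite{MRS}.

Now sample a state from $\pi$, add a particle at the origin and stabilise. The \textit{depth} $T$ of the avalanche is the largest level reached, its \textit{size} $S$ is the total number of jumps, and its \textit{area} $A$ is the number of sites at which a particle arrives. The following is our main result.

\begin{theorem}\label{thm:main}
The avalanche is almost surely finite. For $n\geq2$, its tails lie between two positive constants times the following functions:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
 & d=2 & d=3 & d\geq4\\ \hline
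\bbP(T\geq n) & n^{-3/4} & n^{-1}(\log n)^{1/2} & n^{-1}\\
\bbP(S\geq n) & n^{-3/7} & n^{-1/2}(\log n)^{1/4} & n^{-1/2}\\
\bbP(A\geq n) & n^{-1/2} & n^{-1/2} & n^{-1/2}
\end{array}
\]
\end{theorem}

In the notation of the physics literature, the planar exponents are $\tau=10/7$ for the size and $\tau_t=7/4$ for the depth, against $4/3$ and $3/2$ for the deterministic model. The difference comes from multiple topplings, which our last theorem measures. Let $b_n(x)$ be the number of particles that jump from level $n-1$ to the site $x\in H_n$. We will see that $\bbE\sum_x b_n(x)=1$, so the quantity below is the size-biased mean of this number.

\begin{theorem}\label{thm:multiple}
For $n\geq2$, the quantity $\bbE\sum_{x\in H_n}b_n(x)^2$ is of order $n^{1/4}$ if $d=2$, of order $(\log n)^{1/2}$ if $d=3$, and of order $1$ if $d\geq4$.
\end{theorem}

\begin{remark}
We do not treat jump laws with upward jumps, and in particular we do not obtain the exponents of the conservative isotropic model considered in \cite{CFT}. Upward jumps destroy the independence of the levels, which is essential to our proof.
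\end{remark}

\subsection{Proof outline}

The proof of Theorem \ref{thm:state}, in Section \ref{sec:state}, starts from an exact sampling procedure, adapted from Levine and Liang \cite{LL} and Campailla and Forien \cite{CF}. We then enclose the state of a box between two stabilisations with deterministic boundary inflows, whose mean difference is explicit. Replacing a random inflow by deterministic ones is also the idea behind \cite[Theorem 1.1]{JJM}.

For Theorem \ref{thm:main} we follow the avalanche level by level. As observed in \cite{DR,KMT}, the number $Y_t$ of particles entering level $t$ is a martingale. More generally, each harmonic function of the walk gives a martingale. We introduce a set $\Xi_t$ of occupied sites, and show in Propositions \ref{prop:lower} and \ref{prop:upper} that each site of $\Xi_t$ contributes a noise of order one. For the lower bound, we hold back a sparse set of particles and release them last. Many of them then face independent binary choices, despite the correlations of the state.

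It remains to find the size of $\Xi_t$, and this is where \cite{KMT,PB} appeal to scaling. We bound it from both sides. A nonnegative martingale cannot accumulate much noise before it either vanishes or becomes large. Applied to the martingale that predicts $b_n(y)$, this shows that $\Xi_t$ cannot be too large. In the other direction, if $\Xi_t$ were small, there would be too little noise to prevent the particles from spreading like heat, which would make $\Xi_t$ large. The two bounds match in every dimension, logarithms included.

\paragraph*{Notation.}
We write $\N_0=\{0,1,\dots\}$, $|f|=\sum_x f(x)$, $\langle h,f\rangle=\sum_x h(x)f(x)$ and $\|f\|^2=\langle f,f\rangle$. The positive constants $c,C,\kappa$ depend only on $p$ and on $k$ or $\lambda$, and may change from line to line. The symbol $\asymp$ means equality up to such constants. A function $h$ is \textit{harmonic} at $x$ if $h(x)=\sum_z p(z)h(x+z)$. We let $G(x,y)$ be the expected number of visits to $y$ of the random walk with step law $p$ started at $x$. This walk spends a geometric time of mean $1/\eps$ in each level, so that
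\begin{equation}\label{eq:green}
G(x,y)\leq Ce^{-\kappa|x-y|}\qquad\text{if } y_d-x_d\in\{0,1\}.
\end{equation}

\section{Diaconis-Fulton representation}\label{sec:DF}

We use a form of the site-wise construction which covers the two models at once.

\subsection{Stabilisation}

Fix a state $\eta$ and an \textit{input} $f:\Z^d\to\N_0$ of added particles. Each site $x$ carries independent \textit{arrows} $\tau_{x,1},\tau_{x,2},\dots$, where $\tau_{x,j}-x$ has law $p$. It also carries a sequence $(\beta_x(j))_{j\geq0}$, with $\beta_x(0)=\eta(x)$, which gives the number of particles that $x$ keeps once $j$ particles have arrived:
\begin{itemize}
\item for the SSM, $\beta_x(j)$ is the remainder of $\eta(x)+j$ modulo $k$;
\item for ARW, the $\beta_x(j)$ with $j\geq1$ are i.i.d.\ Bernoulli variables with parameter $\lambda/(1+\lambda)$, independent of the arrows.
\end{itemize}
We call the arrows and these Bernoulli variables the \textit{instructions}. In the usual construction of ARW, $\beta_x(j)$ indicates whether a sleep instruction follows the $(j+\eta(x)-1)$-th jump instruction at $x$.

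The function $e_x(j)=j+\eta(x)-\beta_x(j)$ is nondecreasing. If $u(y)$ jumps have been made from each site $y$, the number of arrivals at $x$ is
\begin{equation}\label{eq:arrivals}
N(x)=f(x)+\sum_y\big|\{j\leq u(y):\tau_{y,j}=x\}\big|,
\end{equation}
and a further jump from $x$ is \textit{legal} if $u(x)<e_x(N(x))$. To \textit{stabilise} $f$ in a set $V$ means to perform all legal jumps from $V$. A legal jump remains legal until it is performed. Hence the final values of $u$ and $N$ do not depend on the order of the jumps, and they are nondecreasing in $f$ and in $V$. This is the Abelian property \cite{RS}. The final state is $\eta'(x)=\beta_x(N(x))$, and
\begin{equation}\label{eq:balance}
u=N+\eta-\eta'\qquad\text{on }V.
\end{equation}

The instructions which have not been read are independent of the past. This has two consequences. First, stabilising $f_1$, and then $f_2$ with new instructions, has the same law as stabilising $f_1+f_2$. We call this the \textit{restart property}. Second, Wald's identities apply when the number of jumps has finite mean. The expected number of jumps from $x$ to $y$ is then $p(y-x)\,\bbE u(x)$. Moreover, if $h$ is bounded and harmonic on $V$, the sum $J(h)$ of the increments $h(y)-h(x)$ over all the jumps $x\to y$ satisfies
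\begin{equation}\label{eq:wald}
\bbE J(h)=0,\qquad \bbE J(h)^2=\sum_{x}\bbE u(x)\sum_z p(z)\big(h(x+z)-h(x)\big)^2 .
\end{equation}

\subsection{Free moves}\label{sec:free}

Some jumps can be made without looking at the state. Starting from $u=0$, a \textit{free move} consists in making $k$ jumps from a site $x$ at which $N(x)-u(x)\geq k+1$. These jumps are legal. For the SSM this is because $u(x)$ remains a multiple of $k$, and for ARW because $e_x(j)\geq j-1$.

After some free moves, set $\xi=N-u$, and note that $\xi(x)\geq1$ wherever $N(x)\geq1$. The remaining instructions at $x$ are the arrows $\tau_{x,u(x)+j}$ and the variables $\beta_x(u(x)+j)$, for $j\geq1$. They have the same law as the original ones. Thus \textit{the rest of the stabilisation is distributed as the stabilisation of the input $\xi$ in the original state $\eta$}, and $\xi$ is independent of $\eta$.

\section{Proof of Theorem \ref{thm:state}}\label{sec:state}

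\subsection{Exact sampling}

For $V\subset\Z^d$, define a random input $\sigma_V$ as follows. Put $k$ particles on each site of $V$. Independently at each site, choose a uniform number in $\{0,\dots,k-1\}$ and displace that many particles by independent steps of law $p$. Discard the particles which land outside $V$.

\begin{lemma}\label{lem:finite}
Let $V$ be finite. The driven-dissipative chain has a unique stationary distribution $\pi_V$, which is preserved by the addition of a particle at any given site. For every deterministic input $f$, stabilising $\sigma_V+f$ in $V$ from the empty state gives a state of law $\pi_V$.
\end{lemma}

\begin{proof}
We use Dhar's algebra of addition operators \cite{Dhar}. For $x\in V$, let $a_x$ be the transition matrix which adds a particle at $x$ and stabilises, and let $a_x$ be the identity for $x\notin V$. These matrices commute by the restart property. Writing $\bar a_x=\sum_z p(z)a_{x+z}$, one free move gives $a_x^{k+1}=a_x\bar a_x^{k}$ for $x\in V$. The addition of $\sigma_V$ corresponds to the matrix
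\[
\Pi=\prod_{x\in V}\bigg(\frac{a_x}{k}\sum_{j=0}^{k-1}a_x^{k-1-j}\,\bar a_x^{\,j}\bigg).
\]
Multiplying the factor indexed by $x$ by $a_x-\bar a_x$ gives $(a_x^{k+1}-a_x\bar a_x^k)/k=0$. So the function $x\mapsto a_x\Pi$ is harmonic on $V$, and it equals $\Pi$ outside $V$. Therefore $a_x\Pi=\Pi a_x=\Pi$ for every $x$.

Since $\sigma_V\geq1$ on $V$, stabilising $\sigma_V$ from a state $\eta$ has the same law as stabilising $\sigma_V+\eta$ from the empty state. Hence all the rows of $\Pi$ are equal to one distribution $\pi_V$, which is preserved by each $a_x$. As $\Pi$ is a convex combination of products of the $a_x$, the chain can go from any state to any state in the support of $\pi_V$. This gives uniqueness.
\end{proof}

\subsection{The stationary state of one level}

Let $H$ be a level. When we stabilise in $H$, the particles which jump down are frozen.

\begin{lemma}\label{lem:level}
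As the finite set $\Lambda$ increases to $H$, the measure $\pi_\Lambda$ converges to a translation-invariant measure $\nu$. Let $\eta$ have law $\nu$, and stabilise in $H$ a deterministic finite input $f$ carried by $H$.
\begin{enumerate}[(i)]
\item The number of jumps is almost surely finite, the final state $\eta'$ has law $\nu$, and $\bbE N(x)=\bbE u(x)=\sum_y f(y)G(y,x)$ for $x\in H$.
\item If $f\leq k$, the pair $(\eta,\eta')$ can be built from independent variables attached to the sites in such a way that, with probability at least $1-Ce^{-\kappa r}$, the value $(\eta(x),\eta'(x))$ agrees with a function of the variables within distance $r$ of $x$.
\item Every state on a finite subset of $H$ has positive probability under $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma=\sigma_H$ and start from the empty state. For a finite $\Lambda\subset H$ and a bounded input $f$, let $N^f_\Lambda$ be the arrival numbers when $\sigma+f$ is stabilised in $\Lambda$. On $\Lambda$, the input $\sigma$ consists of $\sigma_\Lambda$ and of independent additional particles. So by Lemma \ref{lem:finite} the final state has law $\pi_\Lambda$, whatever $f$ is. Let $\rho_\Lambda$ be its mean, let $P$ be the matrix $(p(y-x))_{x,y\in\Lambda}$, and let $G_\Lambda=\sum_{j\geq0}P^j$. By \eqref{eq:arrivals} and \eqref{eq:balance},
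\[
\bbE N^f_\Lambda=\bbE\sigma+f+(\bbE N^f_\Lambda-\rho_\Lambda)P\qquad\text{on }\Lambda.
\]
Since $\bbE\sigma\leq k$, it follows that
\begin{equation}\label{eq:linear}
\bbE N^f_\Lambda\leq\frac{k+\sup f}{\eps},\qquad \bbE N^f_\Lambda-\bbE N^0_\Lambda=fG_\Lambda .
\end{equation}
As $\Lambda$ increases to $H$, the variables $N^f_\Lambda(x)$ increase to a finite limit $N^f(x)$, which does not depend on the sequence of sets. The final states thus converge almost surely, and we let $\nu$ be the law of their limit.

By the restart property, $N^f_\Lambda-N^0_\Lambda$ counts the arrivals caused by $f$ in a state of law $\pi_\Lambda$. For finite $f$, their total has mean at most $|f|/\eps$. The event that this total is at most $K$ depends on finitely many sites, so under $\nu$ it has probability at least $1-|f|/(\eps K)$. The stabilisation under $\nu$ is therefore finite, and its law is the limit of the finite-volume laws. In other words, we can realise $\eta(x)=\beta_x(N^0(x))$, $\eta'(x)=\beta_x(N^f(x))$ and $N=N^f-N^0$. Now (i) follows from \eqref{eq:linear} by monotone convergence, and from \eqref{eq:balance}.

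For (ii), let $\Lambda$ be the box of radius $r$ around $x$ in $H$, and let $\partial$ be the set of its sites which can be reached in one jump from $H\setminus\Lambda$. Suppose that $N^f\leq K$ on $\partial$. Then the jumps from $\Lambda$ in any legal sequence in $H$ form a legal sequence in $\Lambda$ for the input $\sigma+f+K\one_\partial$. Hence
\[
N^f_\Lambda(x)\leq N^f(x)\leq N^{f+K\one_\partial}_\Lambda(x).
\]
Markov's inequality, \eqref{eq:linear} and \eqref{eq:green} give
\[
\bbP\big(N^f(x)\neq N^f_\Lambda(x)\big)\leq C|\partial|\big(K^{-1}+Ke^{-\kappa r}\big).
\]
We choose $K=\lceil e^{\kappa r/2}\rceil$ and apply this bound to $f$ and to $0$. This proves (ii).

For (iii), fix a target state on a finite set $F$. From any state, some input with values in $\{0,\dots,k-1\}$ on $F$ produces the target with probability bounded from below: it suffices to ask that all the emitted particles jump down and, for ARW, that the variables $\beta$ take the required values. There are finitely many such inputs and each one preserves $\nu$, so the target has positive probability.
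\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:state}}

Let $V$ be finite, and start from the product over $t$ of the measures $\pi_{V\cap H_t}$. Add a particle and stabilise the levels from top to bottom. The input received by a level is independent of its state and of its instructions. So, given what happened above, its final state has law $\pi_{V\cap H_t}$. The product measure is thus stationary, and it equals $\pi_V$. By Lemma \ref{lem:level}, $\pi_V$ converges to the measure $\pi$ under which the levels are independent with law $\nu$. The bound on correlations follows from Lemma \ref{lem:level}(ii) with $f=0$. \qed

\section{The avalanche as a martingale}

\subsection{Definition of the process}

We sample a state from $\pi$ and stabilise the levels $H_0,H_1,\dots$ in turn. Let $b_t$ be the input of level $t$ and let $Y_t=|b_t|$. For the avalanche of Theorem \ref{thm:main} we have $b_0=\one_{\{0\}}$ and $\{T\geq n\}=\{Y_n>0\}$. Identifying the levels with $\Z^{d-1}$, the sequence $(b_t)$ is a Markov chain, and we will also start it from other finite inputs $b_0$.

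We stabilise level $t$ in two phases. In the first phase we perform free moves in $H_t$ until none is possible. This ends almost surely, since each jump goes down with probability $\eps$. It leaves the $Y_t$ particles in a configuration $\hat b_t$ on $H_t\cup H_{t+1}$. Let $\xi_t$ be the restriction of $\hat b_t$ to $H_t$, and let $\Xi_t$ be its support. Then
\begin{equation}\label{eq:Xi}
\xi_t\leq k,\qquad \{x:b_t(x)>0\}\subset\Xi_t,\qquad |\Xi_t|\leq Y_t .
\end{equation}
In the second phase we stabilise the input $\xi_t$ in $H_t$. Let $\cE_t$ and $\cF_t$ be the information revealed before and after the first phase, so that $\cE_t\subset\cF_t\subset\cE_{t+1}$. By Section \ref{sec:free}, given $\cF_t$, the states of the levels $t,t+1,\dots$ are still independent with law $\nu$.

Let $h$ be bounded and harmonic on $H_0\cup\dots\cup H_{n-1}$. By \eqref{eq:wald} and Lemma \ref{lem:level}(i), each phase preserves the conditional mean of the sum of $h$ over the moving particles. Hence
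\begin{equation}\label{eq:mart}
M_t=\langle h,\hat b_t\rangle\quad(t<n),\qquad M_n=\langle h,b_n\rangle
\end{equation}
is an $(\cF_t)$-martingale with mean $\langle h,b_0\rangle$. In particular, $(Y_t)$ is a martingale.

Let $Q$ be the law of the horizontal displacement of the random walk until it enters the next level, and let $Q^j$ be its $j$-th convolution power. The variables $\zeta_t=b_{t+1}-b_t*Q$ satisfy $\bbE[\zeta_t\,|\,\cE_t]=0$, and
\begin{equation}\label{eq:duhamel}
b_n=b_0*Q^n+\sum_{t<n}\zeta_t*Q^{n-1-t}.
\end{equation}
We set
\[
\gamma_j=\|Q^j\|^2,\qquad g(n)=\sum_{j<n}\gamma_j,\qquad \psi(n)=\frac{n}{\sqrt{g(n)}} .
\]
The number $\gamma_j$ is the probability that two independent $Q$-walks coincide at time $j$. It is nonincreasing in $j$, and $\gamma_0=1$. The law $Q$ has exponential tails, and it is not carried by an affine hyperplane because the support of $p$ spans $\mathbb R^d$. The local limit theorem thus gives $\gamma_j\asymp(j+1)^{-(d-1)/2}$, whence, for $n\geq2$,
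\begin{equation}\label{eq:g}
g(n)\asymp
\begin{cases}
n^{1/2}&\text{if }d=2,\\
\log n&\text{if }d=3,\\
1&\text{if }d\geq4.
\end{cases}
\end{equation}
We extend $g$ to $[1,\infty)$ by linear interpolation. Then $g$ is nondecreasing and $g(n)/n$ is nonincreasing. So $\psi$ is an increasing bijection of $[1,\infty)$, and $\psi(an)\leq a\psi(n)$ for $a\geq1$.

\subsection{Bounds on the fluctuations}

The proof of Theorems \ref{thm:main} and \ref{thm:multiple} rests on the next two propositions. The first one says that each site of $\Xi_t$ produces some noise within two levels.

\begin{proposition}\label{prop:lower}
There is a vector $z_*\in H_2$ with the following property. Let $h:H_t\cup H_{t+1}\cup H_{t+2}\to[0,1]$ be harmonic on $H_t\cup H_{t+1}$, and let $M=\langle h,\hat b_t\rangle$. Then
\[
\bbE\big[e^{-\langle h,b_{t+2}\rangle}\,\big|\,\cF_t\big]\geq e^{-M}+c\,e^{-CM}\sum_{x\in\Xi_t}h(x+z_*)^2 .
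\]
\end{proposition}

The second one says that there is no other noise, apart from that of independent random walks.

\begin{proposition}\label{prop:upper}
For all $t,j\geq0$,
\begin{align}
\bbE\big[(Y_{t+1}-Y_t)^2\,\big|\,\cF_t\big]&\leq C|\Xi_t|,\label{eq:up1}\\
\bbE\big[\|\zeta_t*Q^j\|^2\,\big|\,\cE_t\big]&\leq C\gamma_j\,\bbE\big[|\Xi_t|\,\big|\,\cE_t\big]+2(\gamma_j-\gamma_{j+1})Y_t.\label{eq:up2}
\end{align}
\end{proposition}

We prove them in Sections \ref{sec:lower} and \ref{sec:upper}, and we deduce the theorems in Section \ref{sec:exponents}.

\section{Creating independent noise: proof of Proposition \ref{prop:lower}}\label{sec:lower}

Throughout this section we condition on $\cF_t$, and we stabilise in the slab $H_t\cup H_{t+1}$. We call \textit{output} the configuration of the particles which reach $H_{t+2}$.

\subsection{Strategy: hold back a sparse set of particles}

Choose $z_2\in H_1$ in the support of $p$, and then $z_1$ in the support of $p$ and not collinear with $z_2$. Set $z_*=2z_2$ and $\Lambda_y=\{y,y+z_1,y+z_2\}$. Let $L$ be a large constant, to be fixed below. Intersecting $\Xi_t$ with a suitable translate of $L\Z^d$, we obtain a set $U\subset\Xi_t$ such that
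\begin{equation}\label{eq:U}
\sum_{y\in U}h(y+z_*)^2\geq L^{-(d-1)}\sum_{y\in\Xi_t}h(y+z_*)^2 .
\end{equation}
For $L$ large, the sets $\Lambda_y$ with $y\in U$ are disjoint.

We first stabilise the input $\hat b_t-\one_U$. By Lemma \ref{lem:level}(i), the resulting state $\eta$ of the slab has law $\nu\otimes\nu$. We then stabilise $\one_U$ with new instructions. By the restart property, the sum of the two outputs is distributed as $b_{t+2}$. From now on, all instructions refer to this second stabilisation.

For $y\in U$, we define an event $\Gamma_y$ and a distinguished instruction $\omega_y$.
\begin{itemize}
\item For the SSM, $\omega_y$ is the $k$-th arrow at $y$. The event $\Gamma_y$ requires that $\eta(y)=k-1$ and $\eta(y+z_1)=\eta(y+z_2)=0$, that the first $k-1$ arrows at $y$ point to $y+z_2$, that the first $k$ arrows at $y+z_2$ point to $y+z_*$, and that $\omega_y\in\{y+z_1,y+z_2\}$.
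\item For ARW, $\omega_y=\beta_y(1)$. The event $\Gamma_y$ requires that $\eta(y)=\eta(y+z_2)=0$, that $\beta_{y+z_2}(1)=0$, and that the first arrows at $y$ and at $y+z_2$ point to $y+z_2$ and to $y+z_*$ respectively.
\end{itemize}
By Lemma \ref{lem:level}(iii), $\bbP(\Gamma_y)$ is a positive constant $c_0$. On $\Gamma_y$, a particle added at $y$ causes arrivals in no site of the slab outside $\Lambda_y$. Depending on the value of $\omega_y$, its output is either empty or consists of $m$ particles at $y+z_*$, where $m=k$ for the SSM and $m=1$ for ARW. Let $B_y$ be the indicator of the second case. Given $\Gamma_y$, it is a Bernoulli variable with a fixed parameter $\theta\in(0,1)$.

\subsection{The isolated sites}

Call a set $W\subset U$ \textit{isolated} if $\Gamma_y$ holds for all $y\in W$, and if the stabilisation of $\one_{U\setminus W}$ causes no arrival in $\bigcup_{y\in W}\Lambda_y$. By monotonicity, a union of isolated sets is isolated. Let $I$ be the largest isolated set. Let $\cG$ be the $\sigma$-field generated by the first stabilisation, by $\eta$, by $I$, and by all the instructions other than $(\omega_y)_{y\in I}$.

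\begin{lemma}\label{lem:isolated}
Given $\cG$, the variables $(B_y)_{y\in I}$ are i.i.d.\ Bernoulli with parameter $\theta$. Moreover, if $L$ is large enough, then $\bbP(y\in I)\geq c_0/2$ for every $y\in U$.
\end{lemma}

\begin{proof}
Fix $W\subset U$. We have $I=W$ if and only if $W$ is isolated and no set $W'\supsetneq W$ is. To decide whether a set $W'\supset W$ is isolated, we check the events $\Gamma_y$ for $y\in W'$, and we run the stabilisation of $\one_{U\setminus W'}$ until the first arrival in $\bigcup_{y\in W'}\Lambda_y$, if there is one. This run reads no $\omega_y$ with $y\in W$. So the event $\{I=W\}$ is unchanged when some of these $\omega_y$ are switched between the two values allowed by $\Gamma_y$. This proves the first claim.

Next, $y\in I$ as soon as $\{y\}$ is isolated. Applying Lemma \ref{lem:level}(i) to the two levels in turn,
\[
\bbP(y\in I)\geq c_0-\sum_{y'\in U\setminus\{y\}}\ \sum_{x\in\Lambda_y}G(y',x).
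\]
By \eqref{eq:green}, the double sum is at most $c_0/2$ for $L$ large.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:lower}}

Let $Z$ be the sum of $h$ over the total output, so that $\bbE Z=M$, and let $\bar Z=\bbE[Z\,|\,\cG]$. Stabilising $\one_{U\setminus I}$ before $\one_I$, we see that
\[
Z=\bar Z+m\sum_{y\in I}h(y+z_*)(B_y-\theta).
\]
For $0\leq a\leq m$, Taylor's formula gives $\bbE[e^{-a(B_y-\theta)}\,|\,\cG]\geq1+ca^2$ on $\{y\in I\}$. Hence, by Lemma \ref{lem:isolated},
\[
\bbE\big[e^{-Z}\,\big|\,\cG\big]\geq e^{-\bar Z}\Big(1+c\sum_{y\in I}h(y+z_*)^2\Big).
\]
We now take expectations. By Jensen's inequality, $\bbE e^{-\bar Z}\geq e^{-M}$. By Markov's inequality, $\bbP(\bar Z>4M/c_0)\leq c_0/4$. So for each $y\in U$, the event $\{y\in I,\ \bar Z\leq4M/c_0\}$ has probability at least $c_0/4$. Therefore
\[
\bbE e^{-Z}\geq e^{-M}+c\,e^{-4M/c_0}\sum_{y\in U}h(y+z_*)^2,
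\]
and we conclude with \eqref{eq:U}. \qed

\section{The variance of one level: proof of Proposition \ref{prop:upper}}\label{sec:upper}

Let $D=\eta-\eta'$ be the difference between the initial and final states of level $t$. Given $\cF_t$, it is the change caused by the input $\xi_t\leq k$ in a state of law $\nu$. It is bounded and centred. By Lemma \ref{lem:level}(ii), $|\bbE[D(x)D(x')\,|\,\cF_t]|\leq Ce^{-\kappa|x-x'|}$. Also, $D(x)\neq0$ requires an arrival at $x$. By Lemma \ref{lem:level}(i) and \eqref{eq:green}, this has conditional probability at most $Ce^{-\kappa\operatorname{dist}(x,\Xi_t)}$, which gives a second bound on the same covariance. Taking the geometric mean of the two bounds and summing,
\begin{equation}\label{eq:cov}
\sum_{x,x'\in H_t}\big|\bbE[D(x)D(x')\,|\,\cF_t]\big|\leq C|\Xi_t|.
\end{equation}
Since $Y_{t+1}-Y_t=\sum_xD(x)$, this proves \eqref{eq:up1}.

For $y\in\Z^{d-1}$, let $h_y(x)=Q^j(y-x)$ on $H_{t+1}$ and $h_y(x)=Q^{j+1}(y-x)$ on $H_t$. This function is harmonic on $H_t$. Let $J(h_y)$ be the sum of its increments over all the jumps from level $t$, in both phases. From \eqref{eq:arrivals} and \eqref{eq:balance} we get
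\[
(\zeta_t*Q^j)(y)=\langle h_y,b_{t+1}\rangle-\langle h_y,b_t\rangle=\langle h_y,D\rangle+J(h_y).
\]
For $x,x'\in H_t$, the Cauchy--Schwarz inequality gives $\sum_yh_y(x)h_y(x')\leq\gamma_{j+1}\leq\gamma_j$. So \eqref{eq:cov} yields
\[
\sum_y\bbE\big[\langle h_y,D\rangle^2\,\big|\,\cF_t\big]\leq C\gamma_j|\Xi_t|.
\]
By Lemma \ref{lem:level}(i), the expected number of jumps from each site is the same as if the particles of $b_t$ performed independent random walks. By \eqref{eq:wald}, the variance of $J(h_y)$ is then also the same. Writing $X_x$ for the point at which a walk started at $x$ enters $H_{t+1}$, we obtain
\[
\sum_y\bbE\big[J(h_y)^2\,\big|\,\cE_t\big]=\sum_xb_t(x)\sum_y\Var\big(h_y(X_x)\big)=(\gamma_j-\gamma_{j+1})Y_t .
\]
The last two displays give \eqref{eq:up2}. \qed

\section{The exponents: proof of Theorems \ref{thm:main} and \ref{thm:multiple}}\label{sec:exponents}

\subsection{The occupied set is not too large}

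We first turn Proposition \ref{prop:lower} into an upper bound on the number of occupied sites.

\begin{lemma}\label{lem:budget}
Let $K>0$, let $h$ take values in $[0,K]$ and be harmonic on $H_0\cup\dots\cup H_{n-1}$, and let $M_t$ be given by \eqref{eq:mart}. Set $w_t=\sum_{x\in\Xi_t}h(x+z_*)^2$. For every finite $b_0$,
\[
\sum_{t=0}^{n-2}\bbE\big[w_t\one_{\{M_t\leq K\}}\big]\leq CK\min\big(\langle h,b_0\rangle,K\big).
\]
\end{lemma}

\begin{proof}
Let $\phi(x)=1-e^{-x/K}$, which is concave. Apply Proposition \ref{prop:lower} to $h/K$, and Jensen's inequality to the free moves of level $t+2$. This gives
\[
\bbE\phi(M_{t+2})\leq\bbE\phi(M_t)-cK^{-2}\,\bbE\big[w_t\one_{\{M_t\leq K\}}\big].
\]
We sum separately over even and odd $t$. By Jensen's inequality again, $\bbE\phi(M_0)$ and $\bbE\phi(M_1)$ are at most $\min(\langle h,b_0\rangle/K,1)$.
\end{proof}

Taking $h=1$ and letting $n\to\infty$, we obtain for $K\geq1$
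\begin{equation}\label{eq:budget}
\sum_{t\geq0}\bbE\big[|\Xi_t|\,\one_{\{Y_t\leq K\}}\big]\leq CK\min(Y_0,K).
\end{equation}
The dimension enters through another choice of $h$.

\begin{lemma}\label{lem:small}
Let $b_0=\one_{\{0\}}$ and $v_t=\bbE|\Xi_t|$. For every $n\geq1$,
\[
\sum_{t<n}v_t\,\gamma_{n-1-t}\leq C\sqrt{g(n)}\qquad\text{and}\qquad\bbE Y_n^2\leq C\psi(n).
\]
\end{lemma}

\begin{proof}
For $y\in H_{n+1}$, let $h_y(x)$ be the probability that the walk started at $x$ enters $H_{n+1}$ at $y$. Let $W_y=\sum_{t<n}\sum_{x\in\Xi_t}h_y(x+z_*)^2$. Replacing $\Xi_t$ by the whole level gives the deterministic bound $W_y\leq g(n)$. Take $K=\sqrt{g(n)}\geq1$. The martingale associated with $h_y$ exceeds $K$ with probability at most $h_y(0)/K$. Together with Lemma \ref{lem:budget}, this gives
\[
\bbE W_y\leq CKh_y(0)+g(n)\,\frac{h_y(0)}{K}\leq C\sqrt{g(n)}\,h_y(0).
\]
We sum over $y$. Since $\sum_yh_y(0)=1$ and $\sum_yh_y(x+z_*)^2=\gamma_{n-1-t}$ for $x\in H_t$, we get the first claim.

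Summing the first claim over the indices $1,\dots,2n$ gives $g(n)\sum_{t<n}v_t\leq Cn\sqrt{g(n)}$. By \eqref{eq:up1}, it follows that $\bbE Y_n^2\leq1+C\sum_{t<n}v_t\leq C\psi(n)$.
\end{proof}

\subsection{The occupied set is not too small}

Next we show that a flux of order $K$ occupies about $K^2$ sites within $\psi^{-1}(K)$ levels.

\begin{lemma}\label{lem:window}
Let $K\geq1$ and $r=\lceil\psi^{-1}(K)\rceil$. If $K\leq Y_0<2K$, then
\[
\sum_{t<2r}\bbE\big[|\Xi_t|\,\one_{\{Y_t\leq3K\}}\big]\geq cK^2 .
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the first time at which $|Y_t-Y_0|>K/2$, and let
\[
\alpha=\sum_{t<2r}\bbE\big[|\Xi_t|\,\one_{\{t<\tau\}}\big].
\]
It suffices to show that $\alpha\geq cK^2$. By \eqref{eq:up1} and Chebyshev's inequality, $\bbP(\tau\leq2r)\leq C\alpha/K^2$. We may therefore assume that $\alpha\leq K^2$ and that $\bbP(\tau>2r)\geq1/2$.

On the event $\{t<\tau\}$, formula \eqref{eq:duhamel} reads
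\[
b_t=b_0*Q^t+\sum_{s<t}\one_{\{s<\tau\}}\,\zeta_s*Q^{t-1-s}.
\]
The terms on the right are orthogonal in $L^2$. We bound them with \eqref{eq:up2}, where the differences $\gamma_j-\gamma_{j+1}$ sum to at most one. This gives
\[
\bbE\big[\|b_t\|^2\one_{\{t<\tau\}}\big]\leq4K^2\gamma_t+C\sum_{s<t}\gamma_{t-1-s}\,\bbE\big[|\Xi_s|\one_{\{s<\tau\}}\big]+5K .
\]
Since $r\geq K\sqrt{g(r)}\geq K$, summing over $t$ yields
\[
\sum_{t<2r}\bbE\big[\|b_t\|^2\one_{\{t<\tau\}}\big]\leq C\big(K^2g(2r)+\alpha\, g(2r)+Kr\big)\leq Cr^2 .
\]
By \eqref{eq:Xi}, we have $Y_t\leq|\Xi_t|^{1/2}\|b_t\|$. So the Cauchy--Schwarz inequality gives
\[
\frac{rK}{2}\leq\sum_{t<2r}\bbE\big[Y_t\one_{\{t<\tau\}}\big]\leq C\sqrt{\alpha}\;r,
\]
which is the claim.
\end{proof}

\begin{lemma}\label{lem:time}
For every finite $b_0$ and every $K\geq1$, the expected number of times $t$ such that $0<Y_t<K$ is at most $C\psi^{-1}(K)$.
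\end{lemma}

\begin{proof}
Let $K'\geq1$ and $r=\lceil\psi^{-1}(K')\rceil$. We cover the times at which $K'\leq Y_t<2K'$ by disjoint windows of length $2r$, each starting at the first such time not yet covered. By Lemma \ref{lem:window} and the strong Markov property, each window contributes at least $cK'^2$ in conditional mean to $\sum_t|\Xi_t|\one_{\{Y_t\leq3K'\}}$. By \eqref{eq:budget}, this sum has mean at most $CK'^2$. So the expected number of windows is bounded, and the expected time spent in $[K',2K')$ is at most $C\psi^{-1}(K')$. It remains to sum over the powers of two $K'<K$, using that $\psi^{-1}(K')\leq(K'/K)\,\psi^{-1}(K)$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:main}}

From now on $b_0=\one_{\{0\}}$, so that $\bbP(\sup_tY_t\geq K)\leq1/K$.

\paragraph{The depth.}
Let $q_n=\bbP(T\geq n)=\bbP(Y_n>0)$. Since $\bbE Y_n=1$, Lemma \ref{lem:small} gives $q_n\geq1/\bbE Y_n^2\geq c/\psi(n)$.

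For the upper bound, let $\delta>0$, $n\geq1/\delta$ and $K=\psi(\delta n)$. Suppose that $Y_{2n}>0$ and $\sup_tY_t<K$. Then $Y_n>0$, and after time $n$ the process spends at least $n$ steps in $(0,K)$. By Lemma \ref{lem:time}, applied at time $n$, and Markov's inequality,
\[
q_{2n}\leq\frac1{\psi(\delta n)}+C\delta\, q_n .
\]
Fix $\delta\leq1$ such that $C\delta\leq1/4$. Then $\psi(2n)q_{2n}\leq2/\delta+\psi(n)q_n/2$. So $\psi(n)q_n$ is bounded along the powers of two, and by monotonicity along all integers. We have proved that
\begin{equation}\label{eq:depth}
\bbP(T\geq n)\asymp\frac1{\psi(n)}=\frac{\sqrt{g(n)}}{n}.
\end{equation}
With \eqref{eq:g}, this is the first line of the table. In particular $T$ is finite, and so is the avalanche, by Lemma \ref{lem:level}(i).

\paragraph{The size.}
The number of jumps from each level has mean $1/\eps$. So for all $s>0$ and $j\geq1$,
\begin{equation}\label{eq:trunc}
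\bbE[S\wedge s]\leq\frac j\eps+s\,\bbP(T\geq j)\leq\frac j\eps+\frac{Cs}{\psi(j)} .
\end{equation}
Taking $j=n$ and $s=n\psi(n)$ gives $\bbP(S\geq n\psi(n))\leq C/\psi(n)$.

Conversely, the sum $R=Y_1+\dots+Y_n$ satisfies $R\leq S$ and $\bbE R=n$. By Lemma \ref{lem:small}, $\bbE R^2\leq n^2\,\bbE Y_n^2\leq Cn^2\psi(n)$. For $n$ large, take $j=\lfloor\eps n/4\rfloor$ and $s=\delta n\psi(n)$ in \eqref{eq:trunc}. If the constant $\delta$ is small enough, then $\bbE[S\wedge s]\leq n/2$. Hence
\[
\frac n2\leq\bbE\big[R\,\one_{\{S\geq s\}}\big]\leq\big(Cn^2\psi(n)\,\bbP(S\geq s)\big)^{1/2},
\]
that is, $\bbP(S\geq\delta n\psi(n))\geq c/\psi(n)$. Thus $\bbP(S\geq s)\asymp n/s$, where $n$ is the solution of $n\psi(n)=s$. By \eqref{eq:g}, this solution is of order $s^{4/7}$ if $d=2$, of order $s^{1/2}(\log s)^{1/4}$ if $d=3$, and of order $s^{1/2}$ if $d\geq4$. This is the second line of the table.

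\paragraph{The area.}
Let $A_t$ be the number of sites of $H_t$ at which a particle arrives. The sites reached during the free moves are those of $\Xi_t$. So $A_t\geq|\Xi_t|$, and Lemma \ref{lem:level}(i) gives $\bbE[A_t\,|\,\cF_t]\leq k|\Xi_t|/\eps$. By \eqref{eq:budget} with $K=\sqrt a$, for every $a\geq1$,
\[
\bbP(A\geq a)\leq\bbP\Big(\sup_tY_t>K\Big)+\frac1a\sum_t\bbE\big[A_t\one_{\{Y_t\leq K\}}\big]\leq\frac{C}{\sqrt a}.
\]
Integrating, we also have $\bbE[A\wedge a]\leq C\sqrt a$.

For the lower bound, let $\tau$ be the first time $t$ at which $|\Xi_0|+\dots+|\Xi_t|\geq a$. It is a stopping time for $(\cF_t)$. By \eqref{eq:up1},
\[
\bbE Y_{\tau\wedge n}^2\leq1+C\,\bbE\sum_{t<\tau}|\Xi_t|\leq1+C\,\bbE[A\wedge a]\leq C\sqrt a .
\]
The stopped martingale thus converges in $L^2$. Its limit has mean one, and it vanishes on $\{\tau=\infty\}$ because $T$ is finite. Therefore $\bbP(A\geq a)\geq\bbP(\tau<\infty)\geq c/\sqrt a$. This completes the proof of Theorem \ref{thm:main}. \qed

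\subsection{Concluding the proof of Theorem \ref{thm:multiple}}

By \eqref{eq:g}, we have to show that $\bbE\|b_n\|^2\asymp\sqrt{g(n)}$. From \eqref{eq:duhamel}, \eqref{eq:up2} and Lemma \ref{lem:small},
\[
\bbE\|b_n\|^2\leq\gamma_n+C\sum_{t<n}v_t\gamma_{n-1-t}+2\leq C\sqrt{g(n)} .
\]
Since $1=(\bbE Y_t)^2\leq v_t\,\bbE\|b_t\|^2$, this also shows that $v_t\geq c/\sqrt{g(n)}$ for all $t\leq n$.

Now apply Proposition \ref{prop:lower} to $\delta h$ and let $\delta\to0$. The terms of order $\delta^2$ give
\[
\Var\big(\langle h,b_{t+2}\rangle\,\big|\,\cF_t\big)\geq c\sum_{x\in\Xi_t}h(x+z_*)^2 .
\]
We use this for the martingale \eqref{eq:mart} with final value $b_n(y)$, at the times $t=n-2,n-4,\dots$, and we sum over $y\in H_n$. As $\gamma_j$ is nonincreasing, we obtain
\[
\bbE\|b_n\|^2\geq c\sum_{0\leq j\leq n-2,\ j\text{ even}}v_{n-2-j}\,\gamma_j\geq\frac{c\,g(n-1)}{\sqrt{g(n)}}\geq c\sqrt{g(n)},
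\]
which concludes the proof. \qed

\end{document}
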